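# Crisp's Foldings of Artin Groups via Weighted Zigzag Algebras

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that every LCM-homomorphism of Artin groups, in the sense of Crisp, is injective. We also prove that the subgroup of an arbitrary Artin group fixed by a group of diagram symmetries is the Artin group of the folded diagram. To our knowledge, both statements were known only for restricted classes, such as type FC. The proofs let the folded group act on complexes over the zigzag algebra of an unfolded graph, and measure these complexes with weights that need not descend to any folded root system.

## 1. Background and Outline

The type $B$ zigzag algebra of Heng and Nge [Nge, Chapter 1] rests on a folding. The Artin group of type $B_n$ maps to that of type $A_{2n-1}$, each generator going to one generator or to a product of two commuting ones. A scalar extension intertwines the two categorical actions. Since the map of groups is known to be injective, the faithfulness theorem of Khovanov and Seidel [KS] passes from type $A$ to type $B$.

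We run this argument backwards. We show directly that a folded group acts faithfully on the unfolded category, and deduce that the map of groups is injective.

The general form of such a map is due to Crisp [Cr1]. An *LCM-homomorphism* sends each generator to the Garside element of a spherical block of generators, in a way that respects least common multiples. Crisp, who worked without infinite labels, proved that these maps are injective on positive monoids, and on groups of spherical type. Godelle [God] allowed infinite labels and proved injectivity in type FC. Castella [Cas], building on Mühlherr [Müh], classified Crisp's maps. Whether they are injective on groups in general has remained open.

**Theorem 1.1 (= Theorem 6.1).** *Every LCM-homomorphism between Artin groups without infinite labels is injective. Infinite labels may also be allowed, provided that the two blocks at such a label consist of commuting generators and every component of their union is non-spherical.*

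The second problem concerns a group $G$ of symmetries of a Coxeter graph. The fixed subgroup of the Artin group was determined in spherical type by Michel [Mic], Dehornoy–Paris [DP] and Crisp [Cr2]. Crisp also treated groups of type FC and two-dimensional groups, using the geometry of the Deligne complex.

**Theorem 1.2 (= Theorem 6.2).** *For every Artin group and every group $G$ of symmetries of its Coxeter graph, the fixed subgroup is the Artin group of the folded graph. Its standard generators are the Garside elements of the spherical $G$-orbits.*

Two features separate a general folding from the one in type $B$. First, a block need not consist of commuting generators. Second, the folded root system need not sit inside the unfolded one.

To see the second point, take a square with consecutive vertices $a,b',a',e$, and join a fifth vertex $b$ to $a$. The blocks $\{b,b'\}$, $\{a,a'\}$, $\{e\}$ give an LCM-homomorphism from the Artin group of the path with labels $5,4$. The first two blocks form a diagram $A_4$, whose Perron vector takes different values at $a$ and $a'$. The last two form a diagram $A_3$, whose Perron vector takes equal values there. No weighting of the five vertices suits both. We resolve this conflict on a tree that unfolds the graph, and then alter the tree far from its roots to keep the weights discrete.

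Our categorical tools come from Khovanov–Seidel [KS], Seidel–Thomas [ST] and Brav–Thomas [BT]. Heng and Licata [HL] extended them to arbitrary labels using fusion categories. The framing vertices, the harmonic heights and the strategy of lowering paths come from the OpenAI preprints [OA1, OA2]. In particular, [OA2] proves the analogue of our Theorem 5.3 for one fusion-labelled unfolding of each Coxeter graph, which gives injectivity for that unfolding. We need the statement for all the graphs of Definition 3.1. We prove it from scratch, using only the top cohomology of a complex. The convex functions that appear are modelled on the Harder–Narasimhan polytopes of [BKT].

### Outline of the paper

Section 2 recalls LCM-homomorphisms and attaches weights to each pair of blocks. Section 3 introduces folded graphs and the action on their zigzag algebras. Section 4 defines heights and studies them inside one spherical coset. Section 5 proves that the folded action is faithful. Section 6 contains the two main theorems.

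## 2. Artin Groups and Their Foldings

### 2.1 Artin groups by generators and relations

Let $\Gamma$ be a Coxeter graph with finite vertex set $S$ and labels $m_{st}$. Let $W$ be its Coxeter group and $A$ its Artin group, with generators $\sigma_s$. For $s\ne t$ put $c_{st}=2\cos(\pi/m_{st})$, which is $2$ when $m_{st}=\infty$. For $J\subseteq S$, let $C_J$ be the matrix with diagonal entries $2$ and off-diagonal entries $-c_{st}$.

The set $J$ is *spherical* if $W_J$ is finite, or equivalently if $C_J$ is positive definite. We then write $w_J$ for the longest element and $\Delta_J$ for its positive lift. An element of $W$ that appears in a product in $A$ stands for its positive reduced lift.

We use the following classical facts.

- **(G1)** The subgroup $A_J$ is the Artin group of the full subgraph on $J$ [vdL].
- **(G2)** Let $J$ be spherical, and write $a\le b$ if $a^{-1}b\in A_J^+$. This order makes each left coset of $A_J$ a lattice, in which $a\sigma_s^{-1}\wedge a\sigma_t^{-1}=a\Delta_{\{s,t\}}^{-1}$. Every element of $A_J$ becomes positive after multiplication by a power of $\Delta_J$ [BS, Del].
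- **(G3)** If $J$ is spherical, then $C_J^{-1}$ has non-negative entries. If $K$ is connected, and some $h\ge0$ satisfies $C_Kh\ge0$ and $C_Kh\neq0$, then $K$ is spherical.
- **(G4)** If $K$ is connected, then $C_K$ has a positive eigenvector, unique up to scale, called its *Perron vector*. Its eigenvalue $\varepsilon_K$ is positive exactly when $K$ is spherical. In that case $\varepsilon_K=2-2\cos(\pi/n)$, where $n$ is the Coxeter number.

### 2.2 LCM-homomorphisms

Let $\Gamma'$ be a second Coxeter graph, with data $S'$, $A'$ and $c'_{uv}$.

**Definition 2.1.** Let $(T_s)_{s\in S}$ be disjoint non-empty spherical subsets of $S'$, called *blocks*. Suppose that whenever $m_{st}<\infty$, the set $T_s\cup T_t$ is spherical and both alternating products of $\Delta_{T_s}$ and $\Delta_{T_t}$ of length $m_{st}$ equal $\Delta_{T_s\cup T_t}$. Then
$$\varphi:A\to A',\qquad \sigma_s\mapsto\Delta_{T_s},$$
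is a homomorphism. We call it a *folding* if the following also holds: whenever $m_{st}=\infty$, neither $T_s$ nor $T_t$ contains an edge, and no component of $T_s\cup T_t$ is spherical.

When $\Gamma$ has no infinite label, these are exactly Crisp's LCM-homomorphisms. We quote their classification in rank two.

**Proposition 2.2** ([Müh], [Cas])**.** *If $m_{st}=2$, no edge joins $T_s$ to $T_t$. If $3\le m_{st}<\infty$, each component of $T_s\cup T_t$ is one of the following.*

1. *A spherical graph with Coxeter number $m_{st}$, in which every edge joins different blocks.*
2. *$A_{2n}$ with $n\ge2$ and $m_{st}=2n$, in which only the middle edge lies inside a block.*
3. *$F_4$ or $E_6$ with $m_{st}=8$, in which the leaves lie in one block and the remaining vertices in the other.*

For $v\in T_s$, write $\varepsilon(v)=\varepsilon_B$, where $B$ is the component of $T_s$ containing $v$.

**Lemma 2.3.** *Let $\varphi$ be a folding and let $m_{st}\ge3$. There is a positive function $p$ on $T_s\cup T_t$ that restricts to a Perron vector on each component of each block, and satisfies*
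$$2\sum_{v\in T_s}c'_{uv}\,\frac{p(v)}{\varepsilon(v)}=c_{st}\,p(u)\qquad(u\in T_t).\tag{2.1}$$
*The same holds with $s$ and $t$ exchanged. When $m_{st}=\infty$, the equality is replaced by $\ge$.*

*Proof.* We treat one component of $T_s\cup T_t$ at a time. In case (1), and when $m_{st}=\infty$, we have $\varepsilon(v)=2$ throughout. The Perron vector of the component then works, by (G4).

In case (2) put $p(i)=p(2n+1-i)=\sin(i\pi/2n)$ for $i<n$, and put $p=\frac12$ on the two middle vertices, where $\varepsilon=1$. Equation (2.1) is then the usual recurrence for sines.

In case (3) the inner vertices form $B_2$ or $A_3$, so that $\varepsilon=2-\sqrt2=2/c_{st}^2$ on them. Give them a Perron vector, and give each leaf $c_{st}$ times the value at its neighbour. Q.E.D.

## 3. Folded Graphs and Their Zigzag Algebras

### 3.1 Folded graphs

**Definition 3.1.** A *folded graph* over $\Gamma$ is a locally finite simple graph $Q=\bigsqcup_{s\in S}Q_s$ with a weight $\mu:Q\to\mathbb R_{>0}$ satisfying the conditions below. Vertices of $Q_s$ have *colour* $s$, and the components of $Q_s$ are called *clusters*.

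- **(F1)** On each cluster, $\mu$ is an eigenvector of the Cartan matrix with an eigenvalue $\varepsilon>0$. Only finitely many values of $\varepsilon$ occur. We put $\beta=\mu/\varepsilon$ on that cluster.
- **(F2)** For $s\neq t$ and $q\in Q_t$, the sum $2\sum_{q'\in Q_s,\;q'\sim q}\beta(q')$ equals $c_{st}\mu(q)$ if $m_{st}<\infty$. It is at least $c_{st}\mu(q)$ if $m_{st}=\infty$.
- **(F3)** The weight $\mu$ takes finitely many values below any given bound.

A *framing* is a finite set $O$ of further vertices, each joined to one vertex of $Q$. We treat $O$ as one more colour, with $Q_O=O$. We write $Q_J=\bigcup_{s\in J}Q_s$.

**Example 3.2 (the tree of words).** This is Lusztig's subregular $W$-graph [Lus]. The vertices of $Q(\Gamma)$ are the non-empty words in $S$ in which consecutive letters are adjacent in $\Gamma$, and which have no alternating factor $sts\cdots$ of length $m_{st}$. Each word is joined to its one-letter extensions and is coloured by its last letter. This is a forest, whose *roots* are the one-letter words.

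For $m=m_{st}\ge3$, the vertices of colours $s$ and $t$ form disjoint paths with $m-1$ vertices, or rays if $m=\infty$. Put $[k]=\sin(k\pi/m)/\sin(\pi/m)$, and $[k]=k$ if $m=\infty$. Define a weight $\delta$ by giving each root the value $1$, and giving the $k$-th vertex of each such path $[k]$ times the value of the first. Then
$$\sum_{q'\in Q_s,\;q'\sim q}\delta(q')=c_{st}\,\delta(q)\qquad(q\in Q_t).\tag{3.1}$$
Every factor $[k]$ is at least $1$, and only finitely many lie below any bound, so (F3) holds. Thus $Q(\Gamma)$ is a folded graph whose clusters are single vertices.

We will use the following observation. Suppose a connected locally finite graph carries a positive function $v$ with $\sum_{q'\sim q}v(q')\le(2-\eta)v(q)$ for a fixed $\eta>0$. Then all its finite subgraphs have spectral radius at most $2-\eta$, so it is an ADE diagram of bounded size. In particular, clusters are ADE diagrams of bounded size.

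For a finitely supported vector $y=\sum y_q\alpha_q$ on $Q\sqcup O$, define
$$x_s(y)=\sum_{q\in Q_s}\mu(q)y_q,\qquad b_{st}(y)=2\sum_{q\in Q_t}\ \sum_{q'\in Q_s,\;q'\sim q}\beta(q')\,y_q .$$
Here $s\in S$, and $t\ne s$ is any colour, possibly $O$. By (F2), $b_{st}=c_{st}x_t$ if $m_{st}<\infty$. If $m_{st}=\infty$, then $b_{st}\ge c_{st}x_t$ on non-negative vectors.

Let $r_s$ be the product of the longest elements of the clusters of colour $s$. It changes only the coordinates in $Q_s$. It negates the formal sum $\beta_s=\sum_{q\in Q_s}\beta(q)\alpha_q$, because Perron vectors are invariant under graph automorphisms. For the Cartan form we have $(\beta_s,y)=x_s(y)-\frac12\sum_tb_{st}(y)$. Hence
$$x_s(r_sy)=\sum_{t\neq s}b_{st}(y)-x_s(y).\tag{3.2}$$

**Lemma 3.3.** *Let $J\subseteq S$ be spherical. Each component $K$ of $Q_J$ is an ADE diagram. Replacing every letter $s$ by $\Delta_{K\cap Q_s}$ turns any reduced word for $w_J$ into $\Delta_K$.*

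*Proof.* Let $\xi=C_J^{-1}(1,\dots,1)$, and put $v(q)=\xi_s\beta(q)$ for $q\in Q_s$. By (F1) and (F2), the Cartan matrix of $Q_J$ sends $v$ to $\mu/2$. This is at least a fixed positive multiple of $v$, which proves the first claim.

By (3.2), the map $x:\mathbb R^K\to\mathbb R^J$ intertwines $r_s$ with the simple reflection $s$. It sends $\alpha_q$ to a positive multiple of $\alpha_s$ when $q\in Q_s$. So a word in the $r_s$ sends $\alpha_q$ to a positive root exactly when the same word in $W_J$ sends $\alpha_s$ to a positive root. Therefore reduced words lift to reduced words, and a word for $w_J$ lifts to one that makes every simple root negative. Q.E.D.

### 3.2 The categorical action

Fix a framed folded graph. Regard its zigzag algebra over $\mathbb C$ as a differential graded algebra, graded by path length and with zero differential. Let $\mathcal D$ be the triangulated category generated by its indecomposable projectives $P_q$.

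Each $P_q$ is $2$-spherical. For $q\ne q'$, the space $\mathrm{Hom}^*(P_q,P_{q'})$ is one-dimensional in degree $1$ if $q\sim q'$, and is zero otherwise. The category has a bounded t-structure whose heart $\mathcal H$ has finite length, with simple objects $P_q$ [Sch]. We apply $x_s$ and $b_{st}$ to objects of $\mathcal H$ through their vectors of composition multiplicities.

The twists $\mathsf T_q$ are defined by the triangles
$$\mathrm{Hom}^*(P_q,F)\otimes P_q\to F\to\mathsf T_qF .$$
They are autoequivalences and satisfy the braid relations of the graph [ST]. On the Grothendieck group they act as the simple reflections. We have $\mathsf T_qP_q\cong P_q[-1]$. If $q\sim q'$, then $\mathsf T_{q'}P_q\cong\mathsf T_q^{-1}P_{q'}$ is an extension of $P_{q'}$ by $P_q$. In particular $\mathsf T_q^{-1}$ is right t-exact.

For spherical $J\subseteq S$, let $\Theta_J$ be the product of the functors $\Delta_K$ over the components $K$ of $Q_J$, and write $\Theta_s=\Theta_{\{s\}}$. Only finitely many factors move a given object. Any finite computation therefore takes place in the category of a finite subgraph.

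**Proposition 3.4.** *The assignment $\sigma_s\mapsto\Theta_s$ defines an action of $A$ on isomorphism classes of objects of $\mathcal D$, in which $\Delta_J$ acts by $\Theta_J$. There is an involution $q\mapsto q^*$ of $Q_J$ such that $\Theta_JP_q\cong P_{q^*}[-1]$.*

*Proof.* The first sentence follows from Lemma 3.3.

For the second, write $\Delta_K=z\sigma_q$, so that $z\sigma_q=\sigma_{q^*}z$. We show that $zP_q\cong P_{q'}$ whenever $z\sigma_q=\sigma_{q'}z$ is reduced, by induction on the length of $z$. If $z\ne1$, it ends in some $\sigma_r$ with $r\neq q$, and then $z\sigma_q$ ends in $\Delta_{\{q,r\}}$. If $r\not\sim q$, we cancel $\sigma_r$, which fixes $P_q$. If $r\sim q$, then $z$ ends in $\sigma_q\sigma_r$, which sends $P_q$ to $P_r$, and we cancel that. Q.E.D.

### 3.3 The top cohomology

An object of $\mathcal H$ is *$J$-supported* if all its composition factors are indexed by $Q_J$. It *has a $J$-top* if it has a quotient $P_q$ with $q\in Q_J$, and *has a $J$-socle* if it has such a subobject. Put $\Sigma_JM=H^0(\Theta_J^{-1}M)$.

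**Lemma 3.5.** *Let $J$ be spherical, $M\in\mathcal H$ and $F\in\mathcal D^{\le d}$.*

1. *For $q\notin Q_J$, the functors $\Theta_J^{\pm1}$ preserve the multiplicity of $P_q$ in each cohomology object. The functor $\Sigma_J$ is right exact, and $H^d(\Theta_J^{-1}F)=\Sigma_JH^d(F)$.*
2. *$\Sigma_JM$ has no $J$-top. In particular, $\Sigma_J$ kills $J$-supported objects.*
3. *$\Theta_JF\in\mathcal D^{\le d}$ if and only if $H^d(F)$ has no $J$-top.*
4. *If $M$ has no $J$-top, then $\Sigma_JM$ surjects onto $M$.*
5. *$\Theta_J^{-1}M$ has cohomology only in degrees $0$ and $-1$. It lies in $\mathcal H$ if $M$ has no $J$-socle.*
6. *$x_s(M)+x_s(\Sigma_sM)\ge\sum_{t\ne s}b_{st}(M)$ for every $s\in S$.*

*Proof.* The twist triangles give a map $\Theta_J^{-1}G\to G$, for every object $G$, whose cone has $J$-supported cohomology. Together with right t-exactness, this proves (1). It also proves (4), since the cokernel of $\Sigma_JM\to M$ is $J$-supported.

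For (2), note that $\mathrm{Hom}(\Theta_J^{-1}M,P_q)=\mathrm{Hom}(M,P_{q^*}[-1])=0$ for $q\in Q_J$.

For (3), the cohomology of $\Theta_JF$ above degree $d$ is $J$-supported. It therefore vanishes exactly when $\mathrm{Hom}(\Theta_JF,P_q[-k])=0$ for all $k>d$ and $q\in Q_J$. This group equals $\mathrm{Hom}(F,P_{q^*}[1-k])$. It is zero for $k>d+1$, and it is $\mathrm{Hom}(H^d(F),P_{q^*})$ for $k=d+1$.

Part (5) follows in the same way from $\mathrm{Hom}(P_q[k],\Theta_J^{-1}M)=\mathrm{Hom}(P_{q^*}[k-1],M)$. Finally, (5) gives $x_s(\Sigma_sM)\ge x_s(r_s[M])$, so (6) follows from (3.2). Q.E.D.

For $w\in W$ we write $\Sigma_wM=H^0(w^{-1}M)$. It is computed by applying the functors $\Sigma_s$ along a reduced word for $w$, starting with the first letter.

## 4. Heights on a Spherical Coset

### 4.1 Heights

Let $E=\bigoplus_{o\in O}P_o$, and put $E_g=g^{-1}E$ for $g\in A$. Fix an integer $d\ge0$ and write $M_g=H^d(E_g)$.

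By a *coset* we mean a left coset $e=gA_J$, together with its spherical *type* $J$. A *facet of type $t$* of $e$ is a coset of $A_{J\setminus t}$ contained in $e$. Joining each coset to its facets gives a connected graph $\mathcal G$. If $s\notin J$ and $J\cup s$ is spherical, we write $e^s=gA_{J\cup s}$.

Let $\mathcal G_d$ be the full subgraph on the cosets $gA_J$ for which $H^k(E_g)$ is $J$-supported for all $k>d$. For a colour $t\notin J$, the numbers $x_t(M_g)$ and $b_{st}(M_g)$ do not depend on $g\in e$, by Lemma 3.5(1).

For $e\in\mathcal G_d$, define $h=h(e)\in\mathbb R^S_{\ge0}$ by $h_t=x_t(M_g)$ for $t\in S\setminus J$, and by
$$2h_s=\sum_{t\in J\setminus s}c_{st}h_t+\sum_{t\notin J}b_{st}(M_g)\qquad(s\in J).\tag{4.1}$$
The last sum includes the colour $O$. The *height* of $e$ is $\sum_sh_s$. It is a finite sum of terms $\kappa\mu(q)$, with $\kappa$ in a fixed finite set of positive numbers. By (F3), only finitely many heights lie below any bound.

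When $e^s$ is defined, put
$$D_s(e)=2h_s-\sum_{t\in J}c_{st}h_t-\sum_{t\notin J\cup s}b_{st}(M_g).$$
For a facet $\xi\in\mathcal G_d$ of $e$ of type $t$, put $f(\xi)=x_t(M_g)-h_t$, where $g\in\xi$. We call $\xi$ *negative* or *null* if $f(\xi)<0$ or $f(\xi)=0$. From now on, all facets considered lie in $\mathcal G_d$.

By (G3) and (4.1), we have the following comparisons.

- **(H1)** $h(e)-h(e^s)$ is $D_s(e)$ times a non-zero non-negative vector.
- **(H2)** $h(\xi)-h(e)$ is $f(\xi)$ times a non-zero non-negative vector.
- **(H3)** Let $e'\subset e$ lie in $\mathcal G_d$ and have type $I$. If the facets of $e$ containing $e'$ of the types in $J\setminus I$ are all negative, then $e'$ is lower than $e$.

### 4.2 Apartments

Fix $e\in\mathcal G_d$ of type $J$, and let $U=\{a\in e: E_a\in\mathcal D^{\le d}\}$. This set is closed upwards for the order of (G2).

**Lemma 4.1.** *Every coset of $\mathcal G_d$ contained in $e$ meets $U$. The set $U$ is closed under meets.*

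*Proof.* In a coset of type $I$, multiplying by $\Delta_I$ kills the highest cohomology as long as it lies above degree $d$, by Lemma 3.5(2). This proves the first claim.

Let $a_1,a_2\in U$ and $b=a_1\wedge a_2$. On the set $Y=\{a\in U:a\ge b\}$, consider the moves $a\mapsto a\sigma_s^{-1}$ that stay in $Y$. They terminate. If $a\sigma_s^{-1}$ and $a\sigma_t^{-1}$ both lie in $Y$, then $M_a$ has no $\{s,t\}$-top. So $a\Delta_{\{s,t\}}^{-1}\in Y$, by Lemma 3.5(3) and (G2). The moves are therefore locally confluent, and hence confluent. Since $a_1\vee a_2$ reduces to both $a_1$ and $a_2$, these two have a common lower bound in $Y$. That bound must be $b$. Q.E.D.

Let $V=\mathbb R^J$ be the reflection representation of $W_J$, with simple roots $\alpha_t$ and dual basis $\omega_t$. Let $M\in\mathcal H$ have the same multiplicities outside $Q_J$ as $M_g$ for $g\in e$. Define $f_M:V\to\mathbb R$ to be linear on each Weyl chamber, with
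$$f_M(w\omega_t)=x_t(\Sigma_wM)-h_t .$$
This is well defined by Lemma 3.5(1). On the dominant chamber, $f_M$ agrees with the linear function $\ell_M(\gamma)=(x(M)-h,\gamma)$, where we keep only the coordinates in $J$.

For $a\in U$ write $f_a=f_{M_a}$. We identify $w\omega_t$ with the facet $awA_{J\setminus t}$, so that $f_a(w\omega_t)$ is the value of $f$ on that facet. These facets form the *apartment* of $a$.

**Lemma 4.2.**

1. *The function $f_M$ is convex.*
2. *Let $a=a'\sigma_j$ with $a'\in U$. Every facet $\gamma$ in the apartment of $a$ with $(\gamma,\alpha_j)\ge0$ also lies in the apartment of $a'$, and satisfies $f_a(\gamma)\le f_a(s_j\gamma)$.*
3. *Suppose that $f_M\ge0$ and $f_M(\pm\alpha_j)=0$. Then $f_M(\omega_j)=0$.*

*Proof.* (1) Suppose that $wt$ is longer than $w$. Then $w\omega_t+wt\omega_t=\sum_{r\in J\setminus t}c_{tr}\,w\omega_r$. Apply Lemma 3.5(6) to $\Sigma_wM$ and subtract (4.1). The result is the convexity inequality across the wall between the chambers $w$ and $wt$.

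(2) Write $\gamma=w\omega_t$ with $s_jw$ longer than $w$. Then $aw=a'\cdot(s_jw)$, which proves the first claim. The object $M_a=\Sigma_jM_{a'}$ has no $j$-top, so $\Sigma_jM_a$ surjects onto $M_a$. Applying the right exact functor $\Sigma_w$ gives the inequality.

(3) Let $L$ be the largest $J$-supported subobject of $M$. For every $L'\subseteq L$, right exactness and convexity give
$$f_M\ge f_{M/L'}\ge\ell_{M/L'}.$$
Hence $\ell_{M/L'}(\alpha_j)=0$ for all $L'$. Running through a composition series of $L$, we find that every colour $r$ occurring in $L$ has $(\alpha_r,\alpha_j)=0$. In particular $j$ does not occur, so $x_j(M)=x_j(M/L)$.

By Lemma 3.5(2), $\Sigma_JM=\Sigma_J(M/L)$. By Lemma 3.5(5), this equals $\Theta_J^{-1}(M/L)$. Equations (3.2) and (4.1) then show that $f_M=\ell_{M/L}$ on the antidominant chamber. Thus $f_M(\omega_j)+f_M(-\omega_j)=0$, and both terms vanish. Q.E.D.

### 4.3 The negative facets

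Two facets of $e$ of different types are *adjacent* if they intersect.

**Proposition 4.3.** *Any two negative facets of $e$ are joined by a chain of adjacent negative facets. Moreover, if $a'\le a$ in $U$ and the apartment of $a$ contains a negative facet, then so does the apartment of $a'$.*

*Proof.* The cone $\{f_a<0\}$ is convex. The smallest face of the Weyl fan containing any one of its points has a negative ray. So the negative facets in one apartment are connected.

If $a=a'\sigma_j$, Lemma 4.2(2) shows that a negative facet in the apartment of $a$, or else its reflection in $s_j$, is a negative facet common to both apartments. This proves the second claim. Given two negative facets, choose elements $a_1,a_2\in U$ in them. Both facets are then connected to the negative facets in the apartment of $a_1\wedge a_2$. Q.E.D.

**Proposition 4.4.** *If $e$ has a negative facet, then every null facet of $e$ is adjacent to a negative facet.*

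*Proof.* We induct on $|J|$. Call a null facet *good* if it is adjacent to a negative one.

*Step 1: a null facet $\xi$ adjacent to a good facet $\xi'$ is good.* By (H2), $h(\xi')=h(e)$. The coset $\xi'$ has a negative facet, and it has a null facet contained in $\xi$. By induction, that null facet meets a negative facet of $\xi'$. The latter lies in a negative facet of $e$, which is then adjacent to $\xi$.

*Step 2: null facets of a type $t$ that is isolated in $J$.* The facets of type $t$ form a sequence $\xi_n$, where $n$ is the exponent of $\sigma_t$. Suppose that $\xi_n\in\mathcal G_d$ and $n<n'$. Lemma 3.5(6) gives $f(\xi_n)+f(\xi_{n+1})\ge0$. Lemma 3.5(2) and (4) give $f(\xi_{n'})\ge f(\xi_{n+1})$. Hence $f(\xi_n)+f(\xi_{n'})\ge0$.

So a null facet of type $t$ excludes negative facets of type $t$. It meets every facet of another type, and is therefore good.

*Step 3: null facets of a non-isolated type.* By Lemma 4.1 and Proposition 4.3, such a facet lies in the apartment of some $a\ge a_0$, where the apartment of $a_0\in U$ contains a negative facet. We induct on the length of $a_0^{-1}a$. Let $\xi$ be the corresponding vector of $V$.

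Suppose first that $f_a$ takes a negative value. By convexity it takes one arbitrarily close to $\xi$, and so in a chamber containing $\xi$.ray of that chamber is then negative, so $\xi$ is good.

Otherwise $f_a\ge0$, and $a=a'\sigma_j$ with $a'\ge a_0$. If $(\xi,\alpha_j)\ge0$, then $\xi$ lies in the apartment of $a'$, and is good. If $(\xi,\alpha_j)<0$, Lemma 4.2(2) shows that $s_j\xi$ is null and lies in the apartment of $a'$. So $s_j\xi$ is good.

The set $Z=\{f_a=0\}$ is a convex cone and a union of faces of the Weyl fan. A path in $Z\setminus0$ from $\xi$ to $s_j\xi$ gives a chain of adjacent null facets, and Step 1 then finishes the proof. The straight segment is such a path unless $\xi$ is proportional to $\alpha_j$. In that case $j$ is not isolated, so $\omega_j$ is not proportional to $\alpha_j$. Lemma 4.2(3) gives $\omega_j\in Z$, and we take the broken line through $\omega_j$. Q.E.D.

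## 5. Faithfulness of the Folded Action

**Lemma 5.1.** *Let $e\in\mathcal G_d$ have type $J$, with $D_s(e)>0$ and $D_t(e)\ge0$ for distinct $s,t$. Then $J\cup\{s,t\}$ is spherical, and $D_t(e^s)\ge D_t(e)$.*

*Proof.* Every component of $J\cup\{s,t\}$ that omits $s$ or $t$ is spherical. Let $K$ be a component containing both. Since $b_{st}\ge c_{st}x_t$, the vector $C_Kh$ is non-negative, with a positive entry at $s$. So $K$ is spherical by (G3). The inequality follows from (H1). Q.E.D.

**Proposition 5.2.** *For $d\ge0$ and $\theta\ge0$, the cosets in $\mathcal G_d$ of height at most $\theta$ span a connected graph. Every coset in $\mathcal G_d$ of positive height has a lower neighbour.*

*Proof.* We first prove two local claims.

*Claim A. Any two lower neighbours of $e$ are joined through cosets lower than $e$.*

Two neighbours $e^s$ and $e^t$ are joined through $(e^s)^t$, by Lemma 5.1. Two negative facets are joined by Proposition 4.3 and (H3). For a neighbour $e^s$ and a negative facet $\xi$, (H2) gives $D_s(\xi)\ge D_s(e)>0$. So they are joined through $\xi^s$.

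*Claim B. Let $e$ and $e^s$ have equal height. If either has a lower neighbour, then some lower neighbour of $e$ is adjacent in $\mathcal G_d$ to a lower neighbour of $e^s$.*

Here $D_s(e)=0$ and $h(e)=h(e^s)$. By Lemma 5.1, $e^t$ is a lower neighbour of $e$ exactly when $(e^s)^t$ is a lower neighbour of $e^s$. If $\xi$ is a negative facet of $e$, then $\xi^s$ is a negative facet of $e^s$.

It remains to suppose that $e^s$ has a negative facet. Since $e$ is a null facet of $e^s$, Proposition 4.4 gives a negative facet $\eta$ of $e^s$ that meets $e$. The facet of $e$ of the same type through a common element is negative, and is contained in $\eta$. This proves Claim B.

Now take a path in $\mathcal G_d$, and a maximal segment at its greatest height that contains neither endpoint. The cosets just before and after the segment are lower. By Claims A and B, the segment can be replaced by a path through lower cosets. Only finitely many heights lie below the initial maximum. Hence any path in $\mathcal G_d$ can be replaced by one that never rises above the higher of its endpoints.

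For $d\ge1$, the cosets of height zero in $\mathcal G_d$ are exactly those of $\mathcal G_{d-1}$. Any path in $\mathcal G$ lies in some $\mathcal G_{d'}$. Lowering it for $d',d'-1,\dots,d$ in turn proves the first assertion.

For the second, join the given coset to $\{1\}$, which has height zero, by a path that never rises above its starting height. Apply Claim B along the initial segment of constant height. Q.E.D.

**Theorem 5.3.** *Let $Q$ be a framed folded graph over $\Gamma$. Let $X\subseteq S$ be the set of colours having no vertex adjacent to $O$. Then the stabiliser of $E$ in $A$ is $A_X$.*

*Proof.* Clearly $A_X$ fixes $E$. Conversely, let $g$ fix $E$, and take $d=0$. Then $\{g\}$ and $\{1\}$ both have height zero, so they are joined through cosets of height zero.

Each $P_o$ occurs once in every $M_a$. So $b_{sO}(M_a)>0$ for $s\notin X$. By (4.1), a coset of height zero has type contained in $X$. The whole path therefore lies in $A_X$. Q.E.D.

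## 6. Main Theorems

### 6.1 Injectivity of LCM-homomorphisms

**Theorem 6.1.** *Every folding $\varphi:A\to A'$ is injective. More precisely, for $X\subseteq S$ and $T_X=\bigcup_{s\in X}T_s$, we have $\varphi^{-1}(A'_{T_X})=A_X$.*

*Proof.* By (G1), we may assume that the blocks cover $S'$. Let $\varphi(g)\in A'_{T_X}$, and fix a word for $g$.

Take the tree of words $Q'=Q(\Gamma')$, with its weight $\delta$. Attach a framing vertex to each root outside $T_X$. Then $A'$ acts on the associated category, and $\varphi(g)$ fixes $E$.

Recolour $Q'$ by $S$, giving colour $s$ to the words that end in $T_s$. By Proposition 3.4 for $\Gamma'$, the element $\Delta_{T_s}$ acts as the product $\Theta_s$ of the half twists of the clusters of colour $s$. So our word in the $\Theta_s^{\pm1}$ fixes $E$.

*Step 1: weights on $Q'$.* For $m_{st}\ge3$, call the components of $Q'_s\cup Q'_t$ *pieces*. On a piece, give a word $q$ with last letter $v$ the weight $\delta(q)p(v)$, with $p$ as in Lemma 2.3. By (3.1) and (2.1), this weight satisfies (F1) and (F2) within the piece. A cluster that lies in no piece is weighted in the same way, using a Perron vector for $p$.

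Two pieces sharing a cluster induce proportional weights on it, since both are Perron vectors. As $Q'$ is a forest, so is the incidence graph of clusters and pieces. We can therefore rescale the pieces so that their weights agree. This gives a weight $\mu$ on $Q'$ satisfying (F1) and (F2). It may fail (F3), because the rescaling factors can tend to zero.

*Step 2: cutting the tree.* Each letter of our word enlarges the support of an object by a bounded distance. So the computation showing that the word fixes $E$ takes place in a finite ball $B$ around the roots.

Each piece contains at most one cluster with more than one vertex. Indeed, such clusters occur only in cases (2) and (3) of Proposition 2.2. A piece over $A_{2n}$ or $E_6$ is a copy of that graph. A piece over $F_4$ is a copy of $E_6$, whose three inner vertices form one cluster.

Let $Q^\circ$ be the union of the clusters and pieces that meet $B$, together with all pieces through any cluster of theirs that has more than one vertex. It involves finitely many pieces. By the previous paragraph, every cluster of $Q^\circ$ that has lost one of its pieces is a single vertex outside $B$.

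*Step 3: completing the tree.* Suppose that a vertex $q$ of colour $s$ has no piece for some $t$ with $m_{st}\ge3$. Attach a new path starting at $q$, coloured alternately $s$ and $t$, with $m_{st}-1$ vertices including $q$. Use a ray if $m_{st}=\infty$. Give its $k$-th vertex the weight $[k]\mu(q)$. Repeat this at all old and new vertices.

The resulting graph $Q$ satisfies (F1) and (F2). On $Q^\circ$, its weights lie in finitely many scalar multiples of the set of values of $\delta$. Every other weight is one of these multiplied by a product of numbers $[k]$. So (F3) holds as well, and $Q$ is a folded graph over $\Gamma$.

The graphs $Q$ and $Q'$ agree on $B$ and on all edges at $B$. Hence $g$ fixes $E$ in the category of $Q$. Theorem 5.3 gives $g\in A_X$. The reverse inclusion is clear, and $X=\varnothing$ gives injectivity. Q.E.D.

### 6.2 Fixed subgroups of symmetries

Let $G$ be a group of automorphisms of $\Gamma'$. Let $(T_s)_{s\in S}$ be the spherical $G$-orbits in $S'$, and put $r_s=w_{T_s}$. Define $m_{st}$ to be the order of $r_sr_t$ if $T_s\cup T_t$ is spherical, and $\infty$ otherwise. Let $A$ be the Artin group with these labels. Then $\sigma_s\mapsto\Delta_{T_s}$ defines a homomorphism $\varphi:A\to(A')^G$ [Cr2].

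**Theorem 6.2.** *The homomorphism $\varphi:A\to(A')^G$ is an isomorphism.*

*Proof of injectivity.* By (G1), we may discard the non-spherical orbits. The components of a spherical orbit are single vertices or single edges, all of one type. So a constant function $p$ on $T_s$ is a Perron vector on each component.

Put $\beta_s=\sum_{v\in T_s}p(v)\alpha_v/\varepsilon(v)$ in the root space of $\Gamma'$, and choose the constant so that $(\beta_s,\beta_s)=1$. Then $(\beta_s,\alpha_v)=p(v)$ for $v\in T_s$. By $G$-invariance,
$$(\beta_s,\alpha_u)=-\tfrac c2\,p(u)\qquad(u\in T_t),\qquad\text{where } c=-2(\beta_s,\beta_t).$$

If $c<2$, the positive vector $\beta_s+\beta_t$ pairs positively with every simple root of $T_s\cup T_t$. That set is then spherical by (G3). So $m_{st}=\infty$ implies $c\ge2$.

If $T_s\cup T_t$ is spherical, then $r_s$ and $r_t$ act on the plane spanned by $\beta_s$ and $\beta_t$ as the reflections in these vectors. The open sector on which both vectors are positive lies in the fundamental chamber. Its translates under $\langle r_s,r_t\rangle$ are therefore disjoint, which forces $c=2\cos(\pi/m_{st})$.

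Thus (2.1) holds for all pairs with a single function $p$. The forest $Q(\Gamma')$, recoloured by $S$ and weighted by $\delta p$, is a folded graph over $\Gamma$. Frame all its roots. An element of $\ker\varphi$ fixes $E$, and so it is trivial by Theorem 5.3.

*Proof of surjectivity.* We now apply Sections 4 and 5 to $A'$ itself, with all its generators. We use the folded graph $Q(\Gamma')$ with all roots framed. The group $G$ acts on this graph, preserving the weight and the framing. It therefore preserves all heights.

Call a coset of $A'$ *symmetric* if its type is $G$-stable and it contains a $G$-fixed element. We first note that two fixed elements of a symmetric coset of type $J$ differ by an element of $\varphi(A)$. Indeed, a positive fixed element of $A'_J$ that is divisible by a generator is divisible by the Garside element of its orbit. By induction on length it lies in $\varphi(A)$. This applies to $\Delta_J$, and hence by (G2) to every fixed element of $A'_J$.

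Next, let $e\in\mathcal G_d$ be symmetric, of type $J$ and of positive height. We claim that some lower symmetric coset in $\mathcal G_d$ contains $e$ or is contained in it. By Proposition 5.2, one of the following two cases occurs.

1. *Some $D_s(e)$ is positive.* The set of all such $s$ is $G$-stable. By Lemma 5.1 we may add its elements to $J$ one at a time, lowering the height at each step. The resulting coset is symmetric.

2. *The coset $e$ has a negative facet.* Choose an element of $U$ in that facet, and let $a$ be the meet of its $G$-orbit. Then $a$ is fixed, and it lies in $U$ by Lemma 4.1. By Proposition 4.3, $f_a$ takes a negative value. Since $f_a$ is convex and $G$-invariant, averaging gives a $G$-fixed vector $\gamma$ with $f_a(\gamma)<0$.

   The shortest $w\in W'_J$ whose chamber contains $\gamma$ is unique, and hence fixed. Some $f_a(w\omega_t)$ is negative, and so the same holds for every $t$ in some orbit $T\subseteq J$. The coset $awA'_{J\setminus T}$ is symmetric, and it is lower than $e$ by (H3).

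Now start with $\{g\}$, where $g\in(A')^G$, and apply the claim repeatedly. Whenever the height reaches zero with $d\geq1$, replace $d$ by $d-1$. The process ends at a symmetric coset of height zero in $\mathcal G_0$. As in the proof of Theorem 5.3, with $X=\varnothing$, that coset is $\{1\}$.

Consecutive cosets in this chain are nested and symmetric. Their fixed elements therefore all lie in one left coset of $\varphi(A)$. Hence $g\in\varphi(A)$. Q.E.D.

**Remark 6.3.** Theorem 6.1 covers all of Crisp's LCM-homomorphisms, and Theorem 6.2 covers all symmetries with arbitrary labels. We do not treat every admissible partition in the sense of Mühlherr. An infinite label between blocks that contain edges is handled here only when the blocks are orbits of a group of symmetries.
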